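\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}

\def\cM{{\cal M}}
\def\oM{{\overline{\cal M}}}
\def\cU{{\cal U}}
\def\cX{{\cal X}}
\def\cY{{\cal Y}}
\def\cG{{\cal G}}
\def\cE{{\cal E}}
\def\cL{{\cal L}}
\def\cN{{\cal N}}
\def\cP{{\cal P}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\V{{\mathbb V}}
\def\ch{{\rm ch}}
\def\Aut{{\rm Aut}}
\def\d{{\partial}}
\def\qed{{\hfill $\diamondsuit$}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
}

\title{A Witten--Kontsevich theorem for Picard varieties\\
and moduli of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

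\begin{document}
\maketitle

\section{Introduction}

In~\cite{SZ} S.~Shadrin and D.~Zvonkine found an integrable hierarchy
governing certain numbers which, by a conjecture of Goulden, Jackson,
and Vakil~\cite{GJV}, should be intersection numbers on a compactified
Picard variety over $\oM_{g,n}$. The variety was hypothetical, and the
numbers had to be defined through Hurwitz theory.

We prove a theorem of this kind for the compactifications by stable
sheaves: the universal Picard varieties of
Caporaso~\cite{Cap,KP}, and their analogues for parabolic bundles of
{\em any rank}~$r$. We give a closed formula for the push-forward to
$\oM_{g,n}$ of every power of the theta class. An explicit operator
turns the generating series of the resulting intersection numbers into
a product of KdV $\tau$-functions, one for each irreducible
representation of $U(r)$. All other tautological intersection numbers
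follow by differentiation. This joins two results that go back to
Witten: the KdV equations for $\oM_{g,n}$~\cite{Wit1,Kon} and the volume
formula for the moduli space of bundles on a fixed curve~\cite{Wit2}.

For a fixed smooth curve the intersection pairings were computed by
Jeffrey and Kirwan~\cite{JK}. Over $\oM_{g,n}$ and in rank one, Bae,
Molcho, and Pixton~\cite{BMP} computed the push-forwards of the monomials
in divisor classes of weight at most $2g$, the theta class having
weight~2; see also~\cite{BMSY}. We have no restriction on the weight or on
the rank. The idea that bundles on stable curves should define a field
theory is developed, in rank one and in K-theory, by Frenkel, Teleman, and
Tolland~\cite{FTT}.

The shape of our formula comes from Pixton's formula~\cite{JPPZ} and from
the Chern character of the bundles of conformal blocks, found by Marian,
Oprea, Pandharipande, Pixton, and Zvonkine~\cite{MOPPZ}. Our task is to
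establish such a formula for the moduli spaces of sheaves, which are in
general singular and have reducible fibers. We use the generalized
parabolic bundles of~\cite{Bho,NR,Sun} and adapt two arguments of
Teleman~\cite{Tel1,Tel2}. We do not prove the conjecture of~\cite{GJV}
itself; Remark~\ref{Rem:SZ} explains how the numbers of~\cite{SZ} occur
among ours.

\subsection{The spaces}

We work over $\mathbb C$ and take cohomology with complex coefficients.
Fix $r\geq1$. The {\em alcove} is
$$
A=\{u\in\R^r \mid 0<u^1<\dots<u^r<1\}.
$$
For $u$ in its closure $\overline A$ we put
$$
|u|=\sum_j u^j,\qquad u^*=(1-u^r,\dots,1-u^1),\qquad
h(u)=\frac12\sum_j u^j(1-u^j).
$$
Note that $h(u^*)=h(u)$. Let $N=2g-2+n>0$.

\begin{definition}\label{Def:generic}
Weights $w=(w_1,\dots,w_n)\in\overline A{}^n$ and a real number $s$ are
{\em admissible} if $\chi=\sum|w_i|+rNs$ is an integer. They are
{\em generic} if, in addition, $w\in A^n$ and none of the numbers
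\begin{equation}\label{Eq:walls}
\sum_i\sum_{j\in I_i}w_i^j+as,\qquad
I_i\subset\{1,\dots,r\},\quad a=1,\dots,rN-1,
\end{equation}
is an integer.
\end{definition}

We usually omit $s$ from the notation. For $n\geq1$ and fixed $\chi$ it
is a function of $w$, and the generic weights form the complement of
finitely many hyperplanes in $A^n$. The components of this complement are
called {\em chambers}.

Let $\cX=\cX_{g,n}^\chi$ be the stack of the following data: a stable curve
$(C,x_1,\dots,x_n)$, a torsion-free sheaf $E$ of rank $r$ on every
component of $C$ with $\chi(E)=\chi$, and complete flags
$0=E_{i,0}\subset\dots\subset E_{i,r}=E_{x_i}$. For a saturated subsheaf
$S\subset E$ let $I_i(S)$ be the set of $j$ at which
$\dim(S_{x_i}\cap E_{i,j})$ jumps. Put
$$
a(S)=\chi(S\otimes\omega_{\log})-\chi(S),\qquad
\delta_w(S)=\chi(S)-\sum_i\sum_{j\in I_i(S)}w_i^j-s\,a(S).
$$
Thus $a(S)$ is the sum of the ranks of $S$ on the components of $C$,
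weighted by the degrees of $\omega_{\log}$, and $\delta_w(E)=0$. The sheaf
is {\em semistable} if $\delta_w(S)\leq0$ for all $S$. This is the usual
parabolic semistability with respect to $\omega_{\log}$.

For generic weights semistable sheaves are stable. Their moduli stack,
with the scalar automorphisms removed, is denoted by
$$
p:\cU_{g,n}(w)\longrightarrow\oM_{g,n}.
$$
It depends only on the chamber. For $r=1$ it is a compactified Picard
variety of dimension $4g-3+n$. For $n=0$ genericity means that $\chi$ is
prime to $r(2g-2)$, and we get the spaces of Caporaso and
Pandharipande~\cite{Cap,Pan}.

We need two known facts about these spaces. First, $p$ is
projective~\cite{MY,Pan,Schl}. Second, $\cX$ is flat over $\oM_{g,n}$, and
the locus of vector bundles, which is smooth over $\oM_{g,n}$, is dense in
every fiber~\cite{Fal}. In particular $\cX$ is irreducible, and a
nonempty $\cU_{g,n}(w)$ has relative dimension
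$$
D=r^2(g-1)+1+n\,r(r-1)/2 .
$$

Let $\pi$ be the projection of the universal curve. Put
$$
\xi_{ij}=c_1(E_{i,j}/E_{i,j-1}),\qquad
\zeta=c_1\bigl(R\pi_*(E\otimes\omega_{\log})\bigr)-c_1(R\pi_*E).
$$
The {\em theta class} and its normalized version are
$$
\Theta(w)=-c_1(R\pi_*E)+\sum_{i,j}w_i^j\,\xi_{ij}+s\,\zeta,\qquad
\theta=\Theta(w)-\frac r2\,\lambda_1-\frac{rs(s+1)}2\,\kappa_1 .
$$
Here $\lambda_1$, $\kappa_1=\pi_*c_1(\omega_{\log})^2$, and the classes
$\psi_i$ below are pulled back from $\oM_{g,n}$. By admissibility,
$\Theta$ does not change when $E$ is tensored with a line bundle from the
base, so it is defined on $\cU_{g,n}(w)$. We study
$$
\Omega_{g,n}(w)=p_*e^{\theta}\in H^*(\oM_{g,n}),\qquad
\bigl\langle\tau_{d_1}(w_1)\cdots\tau_{d_n}(w_n)\bigr\rangle_g=
\int_{\cU_{g,n}(w)}e^\theta\,\psi_1^{d_1}\cdots\psi_n^{d_n}.
$$
Both are polynomial on each chamber.

The degree zero part of $\Omega_{g,n}(w)$ is the volume $V_{g,n}(w)$ of a
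fiber of~$p$. For an irreducible representation $\mu$ of $U(r)$, on which
a scalar $z$ acts by $z^{|\mu|}$, put
$$
f_\mu(u)={\rm tr}_\mu(e^{2\pi iu})\prod_{j<k}2\sin\pi(u^k-u^j),\qquad
\varepsilon_\mu=\frac{e^{2\pi is|\mu|}}{\dim\mu\cdot\prod_{j<k}2\pi(k-j)} .
$$
Witten's formula~\cite{Wit2,MW} states that
\begin{equation}\label{Eq:Witten}
V_{g,n}(w)=\sum_{\mu\ {\rm mod}\ \det}
\varepsilon_\mu^{N}\,f_\mu(w_1)\cdots f_\mu(w_n).
\end{equation}
It is usually written for fixed determinant, where the volume is $r^g$
times larger~\cite{DT}. The series converges uniformly, except for $r=2$,
$N=1$, when it converges in~$L^2$.

For $c\in\R/\Z$ we give the slice $A_c=\{u\in A\mid |u|\equiv c\}$ the
measure $du=du^1\cdots du^{r-1}$. By Weyl's integration formula the
$f_\mu$ form an orthonormal basis of $L^2(A)$. Taken modulo $\det$ they
form one of $L^2(A_c)$ for $c\ne0$. We also have
$f_\mu(u^*)=\overline{f_\mu(u)}$.

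\subsection{Results}

Let $\Gamma$ be a stable graph of type $(g,n)$, and let
$\iota_\Gamma:\prod_v\oM_{g_v,n_v}\to\oM_{g,n}$ be its gluing map.

\begin{definition}
A {\em weighting} of $\Gamma$ assigns $w_i$ to the $i$th leg and elements
$u_e,u_e^*\in A$ to the two halves of each edge $e$, in such a way that
the weights $u_v$ around every vertex $v$ are admissible with the
given~$s$.
\end{definition}

To integrate over weightings, choose a spanning tree. For an edge outside
the tree, $u_e$ runs over $A$. For an edge of the tree, it runs over the
slice $A_c$ imposed by admissibility. Changing the tree is a unimodular
change of variables, so the measure is well defined.

\begin{theorem}\label{Thm:graph}
For every $r$, every $n\geq1$, and all generic weights we have
\begin{equation}\label{Eq:graph}
\Omega_{g,n}(w)=\sum_\Gamma\frac{\iota_{\Gamma*}}{|\Aut\,\Gamma|}
\int\prod_vV_{g_v,n_v}(u_v)\prod_{i=1}^ne^{h(w_i)\psi_i}
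\prod_e\frac{1-e^{h(u_e)(\psi_e'+\psi_e'')}}{\psi_e'+\psi_e''}\;du ,
\end{equation}
where the integral is taken over the weightings of $\Gamma$.
\end{theorem}

Now fix an irrational $s$, so that almost all admissible weights are
generic. Let $t_d(u)=\sum_\mu t_{d,\mu}f_\mu(u^*)$, where $\mu$ runs over
all irreducible representations of $U(r)$. Introduce the series
$$
F=\sum_{g,\;n\geq1}\frac{\hbar^{g-1}}{n!}\sum_{d_1,\dots,d_n}\int
\bigl\langle\tau_{d_1}(w_1)\cdots\tau_{d_n}(w_n)\bigr\rangle_g\;
t_{d_1}(w_1)\cdots t_{d_n}(w_n)\,dw .
$$
Here $w_1,\dots,w_{n-1}$ run over $A$, and $w_n$ over the admissible slice.
Let
$$
L=\int_Ah(u)\left(\sum_{d\geq0}t_d(u)\frac{\delta}{\delta t_{d+1}(u)}
-\frac\hbar2\,\frac{\delta^2}{\delta t_0(u)\,\delta t_0(u^*)}\right)du .
$$
The action of $L$ on coefficients is spelled out by the right-hand side
of~(\ref{Eq:rec}).

\begin{theorem}\label{Thm:KdV}
Let $\tau(\hbar;t_0,t_1,\dots)$ be the Witten--Kontsevich $\tau$-function.
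Then
\begin{equation}\label{Eq:KdV}
e^{-L}e^F=\prod_\mu\tau(\varepsilon_\mu^2\hbar;\;
\varepsilon_\mu t_{0,\mu},\,\varepsilon_\mu t_{1,\mu},\dots).
\end{equation}
In particular, for each $\mu$ the series $e^{-L}e^F$ is a $\tau$-function
of the KdV hierarchy in the variables $t_{d,\mu}$.

For all generic $(w,s)$ with $n\geq1$ the brackets obey the following
recursion, in which $\tau_I=\prod_{i\in I}\tau_{d_i}(w_i)$ and
$[n]=\{1,\dots,n\}$:
\begin{align}
\Bigl(3g-3+n-\sum d_i\Bigr)\langle\tau_{[n]}\rangle_g
={}&\sum_i h(w_i)\,\langle\tau_{d_i+1}(w_i)\,\tau_{[n]\setminus i}\rangle_g
\nonumber\\
&-\frac12\int_Ah(u)\,\langle\tau_0(u)\tau_0(u^*)\,\tau_{[n]}\rangle_{g-1}\,du
\label{Eq:rec}\\
&-\frac12\sum_{\substack{g_1+g_2=g\\ I\sqcup J=[n]}}\int_{A_c}h(u)\,
\langle\tau_0(u)\tau_I\rangle_{g_1}\langle\tau_0(u^*)\tau_J\rangle_{g_2}\,du .
\nonumber
\end{align}
\end{theorem}

When $\sum d_i=3g-3+n$, the bracket is $V_{g,n}(w)$ times a
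Witten--Kontsevich number. Hence~(\ref{Eq:rec}) determines all brackets.

To define further classes one passes to the Gieseker model
$\cG\to\cU_{g,n}(w)$. This is a proper birational modification on which
$E$ becomes a vector bundle $\cE$ on a family of semistable
curves~\cite{NS,Schm,Pine}. For a polynomial $P$ let
$$
\kappa[P]=\pi_*P\bigl(c_1(\cE),\dots,c_r(\cE),c_1(\omega_{\log})\bigr).
$$
A {\em tautological class} on $\cG$ is a polynomial in the $\kappa[P]$, the
$\xi_{ij}$, and tautological classes of $\oM_{g,n}$ that is formally
invariant under tensoring $\cE$ with a line bundle from the base.

\begin{theorem}\label{Thm:all}
Let $n\geq0$ and let the weights be generic. The push-forward to
$\oM_{g,n}$ of any tautological class on $\cG$ is obtained from the graph
sums~{\rm(\ref{Eq:graph})} of types $(g,n+m)$ by an explicit rule. The rule
consists of differentiating in the weights, multiplying by tautological
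classes of $\oM_{g,n+m}$, and forgetting $m$ points. In particular, it
computes every tautological intersection number on~$\cG$.
\end{theorem}

The rule is Equation~(\ref{Eq:rule}) of the Appendix.

\begin{example}
Here are two direct checks with $g=n=\chi=1$. Let
$\Delta\subset\oM_{1,2}$ be the section, so that $\Delta^2=-1/24$ and
$\Delta\lambda_1=1/24$.

For $r=1$ the moduli space is $\oM_{1,2}$ and
$\theta=\Delta+(h(w)-\frac12)\lambda_1$. Thus $\theta^2/2=(h(w)-1)/24$.
The recursion gives $h(w)/24-\frac12\int_0^1h(u)\,du$, which is the same.

For $r=2$ take $w=(\frac{1-b}2,\frac{1+b}2)$, a limit of generic weights.
The moduli space is the projectivization of a bundle on $\oM_{1,2}$ with
Chern roots $\Delta,\lambda_1$, and
$$
\theta=\tfrac12\Delta-\tfrac32\lambda_1+\tfrac b2(\xi_{12}-\xi_{11}),
\qquad \theta^3/6=-(7b+b^3)/192 .
$$
We have $V_{1,1}=b/2$, and $V_{0,3}(w,u,u^*)$ is the indicator function of
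$|u^2-u^1-\frac12|<\frac b2$. The recursion gives
$b(1-b^2)/192-b/24$, again the same.
\end{example}

\begin{remark}\label{Rem:SZ}
Take $r=1$ and markings $0,1,\dots,n$, and let $d=\sum b_i$. Combining the
formulas of~\cite{BMP}, \cite{BSSZ}, and~\cite{GJV}, one finds that the
brackets of~\cite{SZ} are the coefficients of the polynomial
$$
\frac{(-1)^g\,d^{\,2g-3+n}}{(2g)!}\int_{\cU_{g,n+1}}\psi_0^{2g-2+n}
\Bigl(\sum_ib_i(\xi_{i1}-\xi_{01})\Bigr)^{2g}.
$$
They are therefore linear combinations of derivatives of our brackets.
This fact is not used below.
\end{remark}

\section{Smooth curves and flat connections}

We begin with the open part of the moduli space, where the answer follows
from the Atiyah--Bott description of the theta class~\cite{AB}. From here
until the Appendix we assume $n\geq1$.

\begin{proposition}\label{Prop:open}
The restriction of $\Omega_{g,n}(w)$ to $\cM_{g,n}$ equals
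$V_{g,n}(w)\prod e^{h(w_i)\psi_i}$.
\end{proposition}

\paragraph{Proof.}
We may assume that the weights are rational. Let $z$ be a coordinate at
$x_i$, and let $e_1,\dots,e_r$ be a frame of $E$ adapted to the flag. The
sections $z^{w_i^j}e_j$ generate a vector bundle on an orbifold curve.
Let $\widehat E$ be its formal twist by
$\omega^{-1/2}\otimes\omega_{\log}^{-s}$. Denoting line bundles and
divisors by their first Chern classes, we have
$$
\ch(\widehat E)=e^{-\omega/2-s\,\omega_{\log}}
\Bigl(\ch(E)+\sum_{i,j}e^{\xi_{ij}}\bigl(e^{-w_i^jx_i}-1\bigr)\Bigr).
$$
This bundle has degree~$0$ on each curve. Over $\cM_{g,n}$ we have
$\pi_*\omega^2=12\lambda_1$, and the Riemann--Roch theorem gives
$$
c_1(R\pi_*E)=\pi_*\bigl(\ch_2(E)-\tfrac12\,c_1(E)\,\omega\bigr)+r\lambda_1 .
$$
Expanding, we obtain
\begin{equation}\label{Eq:AB}
\theta-\sum_ih(w_i)\psi_i=-\pi_*\ch_2(\widehat E)
=-\frac1{2r}\,\pi_*\bigl(\ch_2({\rm End}\,\widehat E)+c_1(\widehat E)^2\bigr).
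\end{equation}

By the Mehta--Seshadri theorem~\cite{MS}, the fibers of $p$ are moduli
spaces of irreducible projectively flat unitary connections. Keeping the
monodromy constant defines a foliation of real codimension $2D$ transverse
to the fibers. Pull it back to the universal curve. The bundle
${\rm End}\,\widehat E$ is flat along the leaves. So is a suitable power of
$\det\widehat E$, once it is normalized to be trivial along $x_1$. This
normalization does not affect $\pi_*c_1(\widehat E)^2$, because the degree
is zero.

Extend these partial connections to connections. Their curvatures lie in
the ideal $\cal I$ generated by the conormal forms of the foliation. These
forms come from the moduli space, so integration over the curve
represents~(\ref{Eq:AB}) by a 2-form in ${\cal I}^2$. Since
${\cal I}^{2D+1}=0$, the $(D+1)$st power of this form vanishes. The
push-forward of its exponential is therefore the constant $V_{g,n}(w)$.
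\qed

\section{Theta functions and unstable sheaves}

To restrict $\Omega$ to the boundary we must compare moduli spaces with
different stability conditions. In this section we show that the
cohomology of the theta line bundle can be computed with no stability
condition at all.

Let $w$ be rational and generic. As in the previous proof, we regard a
sheaf with flags as a sheaf on a curve with orbifold points of some
order~$m$. The formula
$$
\delta_w(S)=\frac1m\sum_{l=0}^{m-1}
\chi\Bigl(S\bigl(\tfrac lm\textstyle\sum x_i\bigr)\Bigr)-s\,a(S)
$$
extends $\delta_w$ to all coherent sheaves on this curve. The extension is
additive, constant in flat families, and positive on nonzero torsion
sheaves.

\begin{definition}
The {\em type} of $E$ is the lexicographic maximum of
$(\delta_w(S),-a(S))$ over all subsheaves $S\subset E$.
\end{definition}

The stable sheaves are those of type $(0,0)$.

\begin{lemma}\label{Lem:strata}
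The maximum is attained on a unique subsheaf $S$, which is saturated, and
$S\oplus E/S$ has the same type as $E$. The sheaves of type at most $t$
form an open substack $\cX_{\leq t}$ of finite type. Those of type $t$ form
a closed substack $\cX_t\subset\cX_{\leq t}$, over which $S$ varies in a flat
family.
\end{lemma}

\paragraph{Proof.}
A subsheaf that maximizes $\delta_w$ is saturated. The identity
$$
\delta_w(S+S')+\delta_w(S\cap S')=\delta_w(S)+\delta_w(S')
$$
shows that the intersection of two such subsheaves is a third one. Hence
there is a smallest one, $S$. The function $\delta_w$ is positive on the
nonzero quotients of $S$ and nonpositive on the subsheaves of $E/S$. This
gives the claim about $S\oplus E/S$. It also gives ${\rm Hom}(S,E/S)=0$.

The type is upper semicontinuous because Quot schemes are proper. An upper
bound on $\delta_w$ bounds the slopes of all subsheaves, so $\cX_{\leq t}$ is
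of finite type. The relative Quot scheme of subsheaves with invariants $t$
maps to $\cX_{\leq t}$ by a proper, injective, and unramified morphism. Such
a morphism is a closed immersion. \qed

\medskip

Only finitely many types lie below a given one. Now take rational weights
$w_0$ in the closure of the chamber of $w$, with parameter $s_0$. Let $k>0$
be an integer such that $kw_0$ and $ks_0$ are integral. Then
$k\Theta(w_0)$ is the first Chern class of an evident line bundle $\cL$ on
$\cX$. The automorphism of $S\oplus E/S$ that scales $S$ acts on $\cL$ with
weight $-k\delta_{w_0}(S)$. On an unstable stratum $\delta_w(S)>0$ throughout
the chamber, so this weight is nonpositive.

\begin{proposition}\label{Prop:vanish}
Let $B$ be a smooth Deligne--Mumford stack over $\oM_{g,n}$. Let
$\cY\to\cX\times_{\oM_{g,n}}B$ be a morphism with $\cY$ smooth, projective
over each open substack of finite type. Assume that $\delta_{w_0}(S)>0$ on
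every unstable stratum whose preimage in $\cY$ has interior points. Then
the derived push-forward of $\cL$ from $\cY$ to $B$ does not change when
$\cY$ is replaced by the preimage of the stable locus.
\end{proposition}

\paragraph{Proof.}
This is the argument of~\cite[Section~2]{Tel1}, applied to a refinement of
our strata. We may assume that $B$ is affine. It suffices to show that
adding one unstable stratum $\cX_t$ does not change the cohomology. We
treat the components of the stratum one at a time.

Choose $m\gg0$ and a vector space $H$ of dimension
$\chi(E\otimes\omega_{\log}^m)$. The isomorphisms
$H\cong H^0(E\otimes\omega^m_{\log})$ present $\cX_{\leq t}$ as $[R/G]$, with
$G=GL(H)$ and $R$ quasi-projective. Its preimage in $\cY$ is $[Y/G]$, with $Y$
smooth and projective over $R$. The stratum has the form $G\times_PR_0$.
Here $P$ is the stabilizer of a subspace $H'\subset H$, and $R_0$ is the
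locus where $H^0(S\otimes\omega_{\log}^m)=H'$.

Let $\rho$ be the one-parameter subgroup with weight $1$ on $H'$ and
weight $0$ on a complement. Every point of $R_0$ has a limit under
$\rho(z)$ as $z\to0$, namely $S\oplus E/S$. Conversely, a point of $R$ that
has a limit in $R$ acquires a subsheaf, whose numerical invariants are
locally constant functions of the limit. By the uniqueness in
Lemma~\ref{Lem:strata}, $R_0$ is thus the full attracting set of a union of
components of the fixed locus. By properness the same holds for its
preimage in $Y$.

The Bia{\l}ynicki-Birula decomposition now filters this preimage by smooth
$P$-invariant cells $T$. Each cell is affine over a component $Z$ of the
fixed locus. The preimage of the whole stratum is filtered by the smooth
locally closed subvarieties $\Sigma=G\times_PT$.

Let $\cN$ be the normal bundle of $\Sigma$ in $Y$. Along $Z$ it is a quotient
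of the normal bundle of $T$, so its $\rho$-weights are negative. The local
cohomology sheaf of $\cL$ along $\Sigma$ has an exhaustive filtration with
quotients
$$
W_l=\cL\otimes\det\cN\otimes{\rm Sym}^l\cN .
$$
All weights of $W_l$ along $Z$ are negative. Indeed, $\cL$ has nonpositive
weight, and by assumption its weight is negative when $\cN=0$.

The $G$-invariant cohomology of $W_l$ is computed by the invariants of the
Levi subgroup of $P$ in $R\Gamma(T,W_l)\otimes\Lambda^*\mathfrak u^\vee$, where
$\mathfrak u$ is the nilradical of the Lie algebra of $P$. The weights of
$\mathfrak u^\vee$ and of the functions on $T$ are nonpositive. Hence there
are no $\rho$-invariants, and the invariant local cohomology vanishes. \qed

\medskip

For $w_0$ and $k$ as above, denote by $\V_k(w_0)$ the derived push-forward of
$\cL$ to $\oM_{g,n}$ from a resolution of singularities of the {\em whole}
stack $\cX$. Resolutions exist by functorial desingularization. The result
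does not depend on the choice, because smooth varieties have rational
singularities.

\begin{corollary}\label{Cor:growth}
Fix $g,n,\chi,j$. Let $w_0\in\overline A{}^n$; if $g=0$, assume that at least
one of its $n$ entries lies in $A$. Then $\V_k(w_0)$ is a bounded complex
with coherent cohomology, and $\ch_j\V_k(w_0)=O(k^{D+j})$. If $w_0$ is
generic, then
$$
\ch_j\V_k(w_0)=k^{D+j}\,p_*\frac{\Theta(w_0)^{D+j}}{(D+j)!}+O(k^{D+j-1}).
$$
The implied constants do not depend on $w_0$.
\end{corollary}

\paragraph{Proof.}
Suppose first that $w_0$ lies in the closure of a chamber whose moduli space
is nonempty. As $\cX$ is irreducible, no unstable stratum has interior
points. By Proposition~\ref{Prop:vanish}, $\V_k(w_0)$ is a push-forward from
a resolution of that moduli space. By Riemann--Roch its Chern character is
the push-forward of $e^{k\Theta(w_0)}$ times a fixed Todd class. There are
finitely many chambers, so both estimates follow.

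Suppose next that no bundle on a smooth curve is $w_0$-semistable. Take a
generic $w$ so close to $w_0$ that $w_0$ lies in the closure of its chamber
and $|\delta_w-\delta_{w_0}|<1/2k$ on all saturated subsheaves. A general
$E$ has a subsheaf with $\delta_{w_0}\geq1/k$. Hence on the open stratum
$\delta_w(S)>1/2k$, and so $\delta_{w_0}(S)>0$.
Proposition~\ref{Prop:vanish} gives $\V_k(w_0)=0$.

It remains to see that there is no other case. By~\cite{MS}, a semistable
bundle with weights $w$ exists on a smooth curve if and only if the
equation
$$
\prod_{l=1}^g[\alpha_l,\beta_l]\;\gamma_1\cdots\gamma_n=e^{-2\pi iNs}
$$
has a solution in $U(r)$ with $\gamma_i$ conjugate to $e^{2\pi iw_i}$. This
holds for $w\in\overline A{}^n$ as well, because the orbifold bundle is still
defined. If $g\geq1$, a solution always exists, since every element of
$SU(r)$ is a commutator.

Let $g=0$. Assume that the first entry of $w_0$ lies in $A$ and that there
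is a solution for $w_0$. Perturb $s$ and $\gamma_2,\dots,\gamma_n$ so that their
weights enter $A$ and the tuple becomes irreducible, and solve for
$\gamma_1$. Its weight stays in $A$, and $\chi$ does not change. At an
irreducible tuple the map to the space of admissible weights is a
submersion. Hence there are generic weights arbitrarily close to $w_0$ with
a nonempty moduli space, and we are in the first case. \qed

\section{The gluing formula}

Here we prove that $\Omega$ is a cohomological field theory whose labels
run over the alcove. Let $\iota:B\to\oM_{g,n}$ be the gluing map of a graph
with one edge. Thus $B=\oM_{g-1,n+2}$ or
$B=\oM_{g_1,|I|+1}\times\oM_{g_2,|J|+1}$.

\begin{lemma}\label{Lem:ae}
If $w$ is generic, then almost every weighting of a stable graph is generic
at all vertices. The integrals in~{\rm(\ref{Eq:graph})} and in
Proposition~{\rm\ref{Prop:glue}} are continuous on each chamber.
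\end{lemma}

\paragraph{Proof.}
By Fubini's theorem it suffices to prove the first claim for one edge, with
weight $u$. In the separating case, genericity of $w$ shows that the slice
$A_c$ has $c\neq0$. Consider an expression~(\ref{Eq:walls}) at a vertex. If
it is not locally constant in $u$, it is almost never an integer.

If it is locally constant, there are two possibilities. The terms in $u$
may cancel or be absent. Or the edge is separating and these terms add up
to $|u|$ or $|u^*|$; then we subtract the expression from the integer
$\chi$ of that vertex. In both cases what remains is, modulo $\Z$, an
expression~(\ref{Eq:walls}) for $w$, which is not an integer.

The integrands are bounded and polynomial on chambers. The second claim
therefore follows by dominated convergence. \qed

\medskip

Let $\nu:\widetilde C\to C$ be the normalization of the distinguished node
over $B$, and let $y,y'$ be the preimages of the node. Denote by $\cal Z$ the
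stack of torsion-free sheaves $\widetilde E$ of rank $r$ on $\widetilde C$,
with $\chi(\widetilde E)=\chi+r$ and with flags at $x_1,\dots,x_n$. Let
$\cP\to\cal Z$ be the Grassmann bundle of rank $r$ quotients
$\widetilde E_y\oplus\widetilde E_{y'}\to Q$. These are the generalized
parabolic bundles of~\cite{Bho}. The rule
$$
E=\ker(\nu_*\widetilde E\to Q)
$$
defines a morphism $\cP\to\cX\times_{\oM_{g,n}}B$.

\begin{lemma}\label{Lem:GPB}
This morphism is projective. It is an isomorphism over the locus where $E$
is locally free at the node, and the preimage of this locus is dense.
\end{lemma}

\paragraph{Proof.}
The sheaf $E'=\nu_*\widetilde E(-y-y')$ is the kernel of a map from $E$ onto
a rank $r$ quotient of its fiber at the node. Conversely, take such a
quotient, and suppose that the kernel $E'$ is a module over
$\nu_*{\cal O}_{\widetilde C}$. Then $E'$ determines $\widetilde E$, and $E/E'$
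embeds in $\widetilde E_y\oplus\widetilde E_{y'}$ and determines~$Q$.

If the node has equation $z_1z_2=0$, the condition on $E'$ says that $z_1$
acts by zero on $E'/(z_1+z_2)E'$ near the node. This module is finite and
locally free over the base, so the condition is closed. Thus $\cP$ is a
closed substack of the Grassmannian of rank $r$ quotients of the fiber of
$E$. Where $E$ is locally free, this Grassmannian is a point and the
condition holds. Finally, $E$ is locally free at the node whenever both
$\widetilde E_y\to Q$ and $\widetilde E_{y'}\to Q$ are isomorphisms. \qed

\begin{proposition}\label{Prop:glue}
For generic $w$ the class $\iota^*\Omega_{g,n}(w)$ equals
$$
\int_A\Omega_{g-1,n+2}(w,u,u^*)\,du\qquad\mbox{or}\qquad
\int_{A_c}\Omega_{g_1,|I|+1}(w_I,u)\otimes\Omega_{g_2,|J|+1}(w_J,u^*)\,du ,
$$
according to whether the edge is nonseparating or separating.
\end{proposition}

\paragraph{Proof.}
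By Lemma~\ref{Lem:ae} we may take $w$ rational. The classes $\lambda_1$ and
$\kappa_1$ are additive under gluing, so we may replace $\theta$ by $\Theta$.
Let $\cY$ be the pull-back of $\cP$ to a resolution of $\cal Z$. For
sufficiently divisible $k$ we compute the push-forward ${\mathbb W}_k$ of
$\cL$ from $\cY$ to $B$ twice.

Apply Proposition~\ref{Prop:vanish} with $w_0=w$. It allows us to restrict
to the preimage of the stable locus. By Lemma~\ref{Lem:GPB} and the density
of vector bundles, this preimage maps birationally onto
$\cU_{g,n}(w)\times_{\oM_{g,n}}B$, once scalars are removed. The latter is
flat over $B$ and generically reduced. Riemann--Roch gives
\begin{equation}\label{Eq:first}
\ch_j{\mathbb W}_k=k^{D+j}\,\iota^*p_*\frac{\Theta^{D+j}}{(D+j)!}
+O(k^{D+j-1}).
\end{equation}

Alternatively, push forward along the Grassmann bundle first. We have
$\det R\pi_*E=\det R\pi_*\widetilde E\otimes(\det Q)^{-1}$. The line bundle
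with class $\zeta$ is the same for $E$ and $\widetilde E$, because
$\omega_{\log}$ is trivial at the node. Hence $\cL$ is $(\det Q)^k$ times the
line bundle defined for $\widetilde E$ by the same formula. By the
Borel--Weil--Bott theorem, the derived push-forward of $(\det Q)^k$ is the
Schur functor
$$
{\mathbb S}_{(k,\dots,k)}(\widetilde E_y\oplus\widetilde E_{y'})=
\bigoplus_{u\,\in\,\overline A\,\cap\,\frac1k\Z^r}
{\mathbb S}_{ku}\widetilde E_y\otimes{\mathbb S}_{ku^*}\widetilde E_{y'},
$$
where partitions have $r$ parts and are written in increasing order. By the
same theorem, each summand is the push-forward of the line bundle with
weights $ku,ku^*$ from the flag bundles at $y$ and $y'$. Therefore
$$
{\mathbb W}_k=\bigoplus_u\V_k(w,u,u^*)\qquad\mbox{or}\qquad
{\mathbb W}_k=\bigoplus_u\V_k(w_I,u)\boxtimes\V_k(w_J,u^*).
$$
In the second case scalars act separately on the two parts of
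$\widetilde C$, and a term vanishes unless both actions are trivial. This
forces $|u|\equiv c$ and determines the two Euler characteristics.

Now apply Corollary~\ref{Cor:growth}. Its assumption holds, since a vertex
of genus~$0$ carries one of the original markings. The relative dimension
drops from $D$ to $D-r$ in the first case and to $D-(r-1)$ in the second.
The number of terms has order $k^r$ and $k^{r-1}$, respectively. By the
proof of Lemma~\ref{Lem:ae}, the nongeneric $u$ lie on finitely many proper
affine subspaces, so their proportion is $O(1/k)$. Thus
$k^{-D-j}\ch_j{\mathbb W}_k$ is, up to $O(1/k)$, a Riemann sum for the
integral in the statement. We conclude by comparing with~(\ref{Eq:first}).
\qed

\section{Graph sums and the KdV hierarchy}

Teleman~\cite{Tel2} showed that a semisimple cohomological field theory of
finite rank is determined by its restriction to smooth curves. We adapt his
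argument to continuous labels. The role of semisimplicity is played by the
fact that $\varepsilon_\mu\neq0$.

\paragraph{Proof of Theorem~\ref{Thm:graph}.}
Let $\Omega'$ be the right-hand side of~(\ref{Eq:graph}). It clearly
satisfies Proposition~\ref{Prop:open}. It also satisfies
Proposition~\ref{Prop:glue}, by the usual computation for Givental's
action~\cite{Giv,PPZ}, which we recall.

The pull-back under $\iota$ is a sum over graphs with a distinguished edge.
If this edge was present before the pull-back, its factor is multiplied by
the excess class $-\psi'-\psi''$ and becomes $e^{h(u)(\psi'+\psi'')}-1$.
Otherwise the edge arises by degenerating a vertex. We then expand the
volume at that vertex by the degree zero part of
Proposition~\ref{Prop:glue}, and the edge gets the factor~$1$. The total is
$e^{h(u)\psi'}e^{h(u^*)\psi''}$, the product of two leg factors, as required.

We prove that $\Phi=\Omega-\Omega'$ vanishes by induction on $N$. Fix $(g,n)$
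and consider only cohomology of degree at most $2\dim\oM_{g,n}$. By Harer
stability, in the form given by Looijenga~\cite{Loo}, there is $G>g+1$ such
that in these degrees
\begin{equation}\label{Eq:stable}
H^*(\cM_{\gamma,m})=H^*(\cM_\gamma)[\psi_1,\dots,\psi_m]
\qquad\mbox{for all $\gamma\geq G$ and all $m$.}
\end{equation}

Let $O\subset\oM_{g+G,n}$ be the open set where the component $C_0$
containing $x_n$ has geometric genus at least $G$. Stratify $O$ by the
topological type of the curve cut along the nodes lying on $C_0$. Each
stratum is a finite quotient of a product
$\cM_{\gamma,m}\times\prod_l\oM_{g_l,n_l}$ with $\gamma\geq G$. The Euler class
of its normal bundle is the product of the classes $-\psi'-\psi''$ over
these nodes. By~(\ref{Eq:stable}) it is not a zero divisor in our range of
degrees.

Order the strata by decreasing $2\gamma-2+m$, and then by decreasing
$\gamma$. Every initial union is then open. The last stratum is
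$$
\Sigma_0=\cM_{G,2}\times\oM_{g,n}.
$$
On all the others $\sum(2g_l-2+n_l)<N$. Hence $\Phi_{g+G,n}$ restricts to
zero on them, by the gluing formula, Proposition~\ref{Prop:open}, and the
induction hypothesis.

Add the strata one at a time. If $\Phi_{g+G,n}$ vanishes on the union of the
previous ones, then on the new union it is the Gysin image of a class $b$ on
the new stratum. Its restriction to that stratum is $b$ times the Euler
class. On every stratum but the last this forces $b=0$. We conclude that the
restriction of $\Phi_{g+G,n}$ to $\Sigma_0$ is divisible by $\psi'+\psi_n$,
where $\psi'$ is the class at the node on $\cM_{G,2}$.

Let $v$ be the weight at the last marking of $\oM_{g+G,n}$, and let $\psi''$
be the class at that marking. The restriction to $\Sigma_0$ equals
$$
\int_{A_c}\Phi_{g,n}(w_1,\dots,w_{n-1},u)\;V_{G,2}(u^*,v)\;
e^{h(u)\psi'+h(v)\psi''}\,du .
$$
By~(\ref{Eq:stable}) we may substitute $\psi'=-\psi_n$ and $\psi''=0$. This
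gives
\begin{equation}\label{Eq:kernel}
\int_{A_c}\Phi_{g,n}(w_1,\dots,w_{n-1},u)\,e^{-h(u)\psi_n}\;
V_{G,2}(u^*,v)\,du=0 .
\end{equation}

Suppose that $1$, $s$, and the $w_i^j$ with $i<n$ are linearly independent
over~$\mathbb Q$. Then $(w_1,\dots,w_{n-1},v)$ is generic for almost all $v$
in the admissible slice, so~(\ref{Eq:kernel}) holds for these $v$.
By~(\ref{Eq:Witten}), the integral operator with kernel $V_{G,2}(u^*,v)$
sends the orthonormal basis $f_\mu(u)$ to the orthogonal system
$\varepsilon_\mu^{2G}f_\mu(v)$. It is therefore injective. Thus $\Phi_{g,n}$
vanishes for almost all weights. By Lemma~\ref{Lem:ae} it vanishes for all
generic weights. \qed

\paragraph{Proof of Theorem~\ref{Thm:KdV}.}
Replace $h$ by $zh$ in~(\ref{Eq:graph}). This multiplies the part of complex
degree $j$ by $z^j$. Differentiate with respect to $z$. A leg factor gets
multiplied by $h(w_i)\psi_i$. An edge factor becomes
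$$
-h(u)\,e^{zh(u)\psi'}e^{zh(u^*)\psi''},
$$
so the edge is cut into two legs. Multiplying by $\prod\psi_i^{d_i}$,
integrating over $\oM_{g,n}$, and setting $z=1$, we obtain~(\ref{Eq:rec}).

Let $F^{(j)}$ be the part of $F$ with $3g-3+n-\sum d_i=j$, and put
$Z(z)=\exp\sum z^jF^{(j)}$. The recursion says that $\d Z/\d z=LZ$. No terms
without markings appear, since for irrational $s$ they are not admissible.
Hence $e^F=e^LZ(0)$, or $e^{-L}e^F=Z(0)$. In each coefficient these sums are
finite, because $L$ preserves the total value of $2g-2+n$ and increases~$j$.

By~(\ref{Eq:Witten}) and the orthonormality of the $f_\mu$, we have
$$
F^{(0)}=\sum_\mu\sum_{g,n}\frac{\hbar^{g-1}\varepsilon_\mu^{2g-2+n}}{n!}
\sum_{d_1,\dots,d_n}t_{d_1,\mu}\cdots t_{d_n,\mu}
\int_{\oM_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}.
$$
This is~(\ref{Eq:KdV}). The rescaling $t\mapsto\varepsilon t$,
$\hbar\mapsto\varepsilon^2\hbar$ preserves the KdV hierarchy, so each factor
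is a KdV $\tau$-function by Kontsevich's theorem~\cite{Kon}. \qed

\section*{Appendix: On higher tautological classes}
\renewcommand{\thesection}{A}
\setcounter{proposition}{0}
\setcounter{subsection}{0}

We prove Theorem~\ref{Thm:all} by trading each class $\kappa[P]$ for an
additional marked point. Now $n\geq0$. Tensoring with $\omega_{\log}$ shifts
$s$ by~$1$ and preserves the tautological classes, so we assume $-1<s\leq0$.

\subsection{Additional marked points}

Recall the structure of the Gieseker model~\cite{NS,Schm}. Its curve is
obtained from $C$ by inserting chains of rational curves at some nodes. On
each chain $\cE$ is globally generated and has no nonzero section vanishing
at both ends. These conditions ensure that the direct image of $\cE$ on $C$
is a flat family of torsion-free sheaves, compatible with base change. This
direct image is~$E$.

Add $m$ new marked points to the Gieseker curve, one after another. When a
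new point meets a node or an earlier marking, insert a rational component
and pull $\cE$ back. Choose a complete flag at each new point. This defines a
proper space $\cG_m\to\cG$.

Now push $\cE$ forward to the stable model of the $(n+m)$-pointed curve.
The contracted chains are subchains of the original ones, so they satisfy
the same conditions. We obtain a morphism $\cG_m\to\cX^\chi_{g,n+m}$ that
preserves the fibers and the flags at all markings.

\begin{lemma}\label{Lem:forget}
For suitable generic weights $w^+$ this is a birational morphism
$\cG_m\to\cU_{g,n+m}(w^+)$.
\end{lemma}

\paragraph{Proof.}
We add one point at a time. Take small $0<\epsilon_1<\dots<\epsilon_r$, put
$s^+=s-\sum\epsilon_j/rN$, and give the new point the weights
$\epsilon_j-s^+$. These data are admissible with the same $\chi$, and
$-1<s^+<0$. We show that the new sheaf $E^+$ is stable. Since stability is
open, the weights can then be moved slightly to make them generic.
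Birationality is clear over smooth curves.

Let $\sigma:C^+\to C$ be the map that forgets the new point, so that
$\sigma_*E^+=E$. It contracts at most one rational component $T$. Let
$S^+\subset E^+$ be a proper nonzero saturated subsheaf, and let $S$ be the
saturation of $\sigma_*S^+$ in $E$. The number $a(S^+)-a(S)$ is the rank of
$S^+$ at the new point. We claim that in the limit $\epsilon=0$
\begin{equation}\label{Eq:ineq}
\delta(S^+)\leq\delta(S).
\end{equation}
If no earlier marking lies on $T$, this follows from
$\chi(S^+)\leq\chi(\sigma_*S^+)\leq\chi(S)$.

Suppose that $x_i\in T$. Then $E^+$ is trivial on $T$, with fiber $E_{x_i}$.
Let $U=S_{x_i}$. The sheaf $S^+$ defines a subbundle on $T$ of some degree
$-b\leq0$, with fibers $U_0$ at the node and $U_1$ at $x_i$. We have
$$
\chi(S^+)=\chi(S)-b-\dim U/(U\cap U_0).
$$
The subbundle contains a trivial subbundle of corank at most $b$, so
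$\dim U_0/(U_0\cap U_1)\leq b$. All weights lie between $0$ and $1$. Hence
the total weight of $U$ exceeds that of $U_1$ by at most
$$
\dim U/(U\cap U_1)\leq\dim U/(U\cap U_0)+b .
$$
This proves~(\ref{Eq:ineq}).

If $S\neq0,E$, then~(\ref{Eq:ineq}) gives $\delta(S^+)<0$ for small
$\epsilon$, uniformly in $S^+$. If $S=0$, then $S^+$ is supported on $T$ and
$\chi(S^+)\leq0$, so $\delta(S^+)\leq-\epsilon_1$. If $S=E$, then $E^+/S^+$ is a
vector bundle on $T$ and a quotient of $\cE|_T$. It is globally generated,
so its Euler characteristic is at least its rank. The earlier weights are
less than~$1$, so $\delta(E^+/S^+)>0$ for small $\epsilon$. In all cases
$\delta(S^+)<0$. \qed

\subsection{The rule}

\paragraph{Proof of Theorem~\ref{Thm:all}.}
Assume first that $n\geq1$. Tautological classes do not depend on the
normalization of $\cE$, so we may normalize it by $\xi_{11}=0$. It suffices
to treat a monomial
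$$
\gamma=\beta\cdot M(\xi)\cdot\kappa[P_1]\cdots\kappa[P_m],
\qquad\beta\in H^*(\oM_{g,n}).
$$
Let $K_l$ be the pull-back of $\psi_{n+1}$ under the map
$\oM_{g,n+m}\to\oM_{g,n+1}$ that retains the $l$th new point. The Chern roots
of $\cE$ at that point are the $\xi_{n+l,j}$; denote their elementary
symmetric functions by $c_{l,1},\dots,c_{l,r}$. The flag variety has Euler
characteristic $r!$. Hence $\gamma$ is the push-forward from $\cG_m$ of
$$
\beta\cdot M(\xi)\prod_{l=1}^m\Bigl(P_l(c_{l,1},\dots,c_{l,r},K_l)\cdot
\frac1{r!}\prod_{j<k}(\xi_{n+l,k}-\xi_{n+l,j})\Bigr).
$$
Write this class as $\sum_\alpha\beta_\alpha M_\alpha(\xi)$, where $\beta_\alpha$
comes from $\oM_{g,n+m}$ and $M_\alpha$ is a monomial of degree $d_\alpha$.

By Lemma~\ref{Lem:forget} we may compute its push-forward on
$\cU_{g,n+m}(w^+)$. On the chamber of $w^+$ the class $\Theta$ is an affine
function of the weights. The vector field
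$\d_{ij}=\d/\d w_i^j-\d/\d w_1^1$ preserves $s$ and satisfies
$\d_{ij}\Theta=\xi_{ij}-\xi_{11}$. Therefore the push-forward of $\gamma$ to
$\oM_{g,n}$ equals
\begin{equation}\label{Eq:rule}
\sum_\alpha\varphi_*\Bigl(\beta_\alpha\cdot M_\alpha(\d)
\Bigl[e^{\frac r2\lambda_1+\frac{rs(s+1)}2\kappa_1}\;
\Omega_{g,n+m}\Bigr]_{d_\alpha-D^+}\Bigr).
\end{equation}
Here $\varphi$ forgets the new points, $D^+=D+mr(r-1)/2$, and the subscript
selects a complex degree. The bracket is the polynomial
$p_*\Theta^{d_\alpha}/d_\alpha!$ on the chamber of $w^+$, which is given by
Theorem~\ref{Thm:graph}.

If $n=0$, first pull the class back to $\cG_1$ and multiply it by
$$
\frac{K_1}{(2g-2)\,r!}\prod_{j<k}(\xi_{1k}-\xi_{1j}).
$$
This does not change its push-forward to $\oM_g$. Now normalize by
$\xi_{11}=0$ and trade the classes $\kappa[P]$ for further points as before.
\qed

\end{document}
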